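\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Ll}{\mathbf L}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mc}{\mathcal M_3^{\mathrm{ct}}}
\newcommand{\A}{\mathcal A}
\newcommand{\As}{\mathcal A_3^*}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\IH}{I\!H}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Cohomology of local systems of odd weight on $\M_3$}
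\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H10 (primary), 14F43, 11F75 (secondary).}
\keywords{Curves of genus three, local systems, Ceresa cycle, Teichm\"uller motives.}

\begin{abstract}
We show that in genus three the Ceresa class is a square root of the Lefschetz operator. This gives a Lefschetz theorem for all symplectic local systems of odd weight on the moduli space of curves of compact type. Apart from three explicit families, their inner cohomology is concentrated in the middle degree. We deduce a formula for their motivic Euler characteristic on $\M_3$, in terms of one pure Galois representation and of Siegel modular forms of genus two, up to contributions of elliptic modular forms.
\end{abstract}

\maketitle

\section{Introduction}

Write $\M_3\subset\Mc$ for the moduli stacks of smooth curves and of stable curves of compact type of genus $3$. The Satake compactification $\As$ of the moduli space of principally polarized abelian threefolds also compactifies $\M_3$. Each partition $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ defines a symplectic local system $\V_\lambda$ of weight $|\lambda|$. Its \emph{inner cohomology} $H^k_!$ is the image of $H^k_c\to H^k$.

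Call an $\ell$-adic Galois representation \emph{elliptic} if each of its constituents occurs in a Tate twist of a (possibly empty) tensor product of the representations $S[k]$ attached to cusp forms for $\SL_2(\Z)$. The sign $\equiv$ means equality in the Grothendieck group modulo elliptic representations. Decompose the restriction of $\V_\lambda$ to $\A_2\times\A_1$ as $\bigoplus_jP_j\boxtimes\V_j$. Let $\HH$ be the standard local system of rank $4$ on $\A_2$, and put $s(\mathbb U)=[H^3_c(\A_2;\mathbb U)]$. Thus $s(\V_{a,b})\equiv S[a-b,b+3]$ is the representation attached to Siegel cusp forms of genus $2$. Our main result is

\begin{thm}\label{main}
Let $|\lambda|$ be odd, and set $T[\lambda]=\IH^6(\As;\V_\lambda)$, which is pure of weight $|\lambda|+6$.
\begin{enumerate}
\item\label{m1} One has $H^k_!(\Mc;\V_\lambda)=0$ for all $k\neq6$, unless $\lambda$ has one of the forms
$$(a+1,a,0),\qquad(a,a,1),\qquad(a+2,a,1).$$
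In these cases $H^k_!(\Mc;\V_\lambda)$ is of Tate type for $k\neq6$.
\item\label{m2} The representation $\IH^k(\As;\V_\lambda)$ is elliptic for all $k\neq6$.
\item\label{m3} The compactly supported Euler characteristic on $\M_3$ satisfies
\begin{align*}
e_c(\M_3;\V_\lambda)\equiv T[\lambda]&+\sum_{j\text{ odd}}s\big(P_j\otimes(\Ll+\Sym^2\HH)\big)-(1+\Ll)\,s(P_0\otimes\HH)\\
&+\sum_{j\geq2\text{ even}}(S[j+2]-\Ll)\,s(P_j\otimes\HH).
\end{align*}
\end{enumerate}
\end{thm}

The cohomology of $\M_{3,n}$ is built from that of the local systems $\V_\lambda$ with $|\lambda|\leq n$. It was determined by Looijenga for $n\leq1$ \cite{L2}, by Tommasi for $n=2$ \cite{To}, and by Bergstr\"om and Wennink for $n=3$ \cite{BW}. Bergstr\"om and Faber computed the Euler characteristic for $n\leq14$, assuming a conjectural correspondence between Galois and automorphic representations \cite{BF}.

For arbitrary $n$ the problem splits in two. Local systems of even weight reduce to the Siegel varieties $\A_g$ with $g\leq3$. Their Euler characteristic on $\A_3$ was conjectured in \cite{BFG} and established by Ta\"ibi \cite{Ta}. Local systems of odd weight have no cohomology on $\A_3$. On $\M_3$ they give the \emph{Teichm\"uller motives} that Bergstr\"om, Faber and van der Geer detected by counting points; see \cite{CFG,vdG}. Part \eqref{m1} is the analogue for these local systems of Faltings' theorem \cite{F} that inner cohomology of $\A_g$ with regular coefficients lies in the middle degree. No regularity is needed in part \eqref{m1}.

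Part \eqref{m3} can be inserted, together with \cite{P,Ta}, into the formulas of \cite{G,GK}. For every $n$ this expresses the cohomology of $\Mb_{3,n}$, modulo elliptic representations, through Siegel modular forms and the $T[\lambda]$. The latter enter only in odd degrees. We do not determine the elliptic terms, nor do we identify $T[\lambda]$. In particular, we do not obtain the Betti numbers of $\Mb_{3,n}$ for all $n$.

The difficulty in Theorem~\ref{main} is the rank of a connecting homomorphism. A local system of odd weight has no cohomology on the hyperelliptic locus, and the locus $\mathcal Q\subset\M_3$ of plane quartics is affine. Hence
$$H^5_c(\Mc;\V_\lambda)=\ker\big(H^5_c(\Mc\setminus\M_3;\V_\lambda)\to H^6_c(\mathcal Q;\V_\lambda)\big).$$
The source of this map involves all the products $S[j+2]\,s(P_j\otimes\HH)$, and affineness gives no information on the kernel.

To control the kernel we change the parity of the coefficients. Put $\W=\V_{1,1,1}$. The Ceresa cycle $C-C^-$ has a class $\nu\in H^1(\Mc;\W)$. Multiplication by $\nu$ gives an operator from odd local systems on $\Mc$ to even local systems on $\A_3$, and another in the opposite direction. We show that \emph{both} composites are the same non-zero multiple of the first Chern class of the Hodge bundle. The Hodge--Riemann relations then yield the following statement, which also covers level structures.

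\begin{thm}\label{lef}
Let $\V=\V_\lambda\otimes\rho$, where $\rho$ is a rational representation of $\Sp_6(\Z)$ with finite image. Assume that $-1\in\Sp_6(\Z)$ acts on $\V$ by $-1$. For every $k\leq5$ there are injective morphisms of Hodge structures
$$G^{k-1}(\A_3;\V\otimes\W)(1)\hookrightarrow G^k(\Mc;\V)\hookrightarrow\IH^{k-1}(\As;\V\otimes\W)(1).$$
Here $G^k$ denotes $\Gr^W_{k+w}H^k_c$ for coefficients of weight $w$.
\end{thm}

On $\M_g$, the contraction of $\nu\cup\nu$ is proportional to the Hodge class, by work of Morita and of Hain and Reed \cite{HR}. This corresponds to one of our two composites. The new point is the other one. The splitting according to parity goes back at least to Hain's study of Torelli space in genus $3$ \cite{H2}. Factoring a Lefschetz operator in order to apply the Hodge--Riemann relations is a familiar device; see for instance \cite{dCM,EW}.

The paper is organized as follows. Both theorems are proved in \S~\ref{ct}, except for the contribution of the boundary of $\As$, which is computed in \S~\ref{bd}. The known results on intersection cohomology that we use are collected in \S~\ref{rev}.

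\subsection*{Notation}\mbox{}

\smallskip
{\small\noindent\begin{tabular}{ll}
$t$&the Torelli morphism $\Mc\to\A_3$, a proper map of smooth stacks of dimension $6$.\\
$U$&the open substack of $\A_3$ of Jacobians of smooth plane quartics.\\
$Z$&the closed substack of $\A_3$ of products; it has dimension $4$.\\
$B$&the boundary $\As\setminus\A_3\cong\A_2^*$; it has dimension $3$.\\
$\eta$&the first Chern class of the Hodge bundle; it is ample on $\As$.\\
$\Ll$&the class of $\Q(-1)$.\\
$\IH^k(\As;\V)$&intersection cohomology with coefficients in the restriction of $\V$ to $\mathcal Q$.
\end{tabular}}

\smallskip
Sheaves on a stack are regarded as sheaves on its coarse space by direct image. With coefficients of characteristic zero this operation is exact and preserves cohomology and duality. Statements about Galois representations refer to $\ell$-adic cohomology over $\overline\Q$, with weights defined by the Frobenius elements at large primes. Elliptic representations are closed under subquotients, extensions, duals and tensor products.

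\section{Cohomology of $\Mc$}\label{ct}

Every abelian variety has the automorphism $-1$. Hence every complex of sheaves on the stack $\A_3$ splits into an even and an odd part, and the odd part has no cohomology. Write $K=Rt_*\Q=K^+\oplus K^-$. For $\V$ as in Theorem~\ref{lef}, the projection formula gives
$$H^\bullet(\Mc;\V)=H^\bullet(\A_3;\V\otimes K^-),$$
and likewise with compact supports. We begin by describing $K^-$.

\begin{lem}\label{fib}
The complex $K^-$ has cohomology sheaves in degrees $0$ and $1$ only. The sheaf $\mathcal H^0(K^-)$ is the extension by zero of a rank one local system $\chi$ on $U$ with $\chi^{\otimes2}=\Q$. The sheaf $\mathcal F=\mathcal H^1(K^-)$ is supported on $Z$, and equals $\HH$ on the dense open substack $\M_2\times\M_{1,1}$ of $Z$. Moreover, $K^-$ is the intersection complex of $\chi$.
\end{lem}

\begin{proof}
The fibre of $t$ over $A$ parametrizes curves of compact type together with an isomorphism of their polarized Jacobian with $A$. By the Torelli theorem there are four cases.
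\begin{itemize}
\item If $A$ is the Jacobian of a plane quartic, the fibre consists of two points, exchanged by $-1$.
\item If $A$ is the Jacobian of a smooth hyperelliptic curve, the fibre is one point.
\item If $A=J(C)\times E$ with $C$ smooth of genus $2$, the fibre is $C$, which parametrizes the attaching point. Here $-1$ acts as the hyperelliptic involution.
\item If $A=E_1\times E_2\times E_3$, the fibre is the union of the curves $E_i$, glued at their origins. The curve $E_i$ parametrizes the difference of the two nodes in a chain with middle component $E_i$. Here $-1$ acts on each $E_i$ by inversion.
\end{itemize}
In the last three cases $-1$ acts trivially on $H^0$ and $H^2$ of the fibre, and by $-1$ on $H^1$. This gives the cohomology sheaves.

Since $t$ is proper and $\Mc$ is smooth, $K^-[6]$ is Verdier self-dual. The support of $\mathcal F$ has codimension $2$, so $K^-$ satisfies the strict support condition. By duality it satisfies the strict cosupport condition as well.
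\end{proof}

Consequently, Proposition~\ref{hodge} applies to the inclusion $\A_3\subset\As$ and gives embeddings
\begin{equation}\label{emb}
G^k(\Mc;\V)\subset\IH^k(\As;\V),\qquad G^k(\A_3;\V\otimes\W)\subset\IH^k(\As;\V\otimes\W).
\end{equation}

\begin{lem}\label{one}
In the derived category of $\A_3$, the space $\Hom(K^-,K^-[2])$ has dimension at most one.
\end{lem}

\begin{proof}
By self-duality, this space is dual to $H^{10}_c(\A_3;K^-\otimes K^-)$. Lemma~\ref{fib} gives an exact sequence
$$H^{10}_c(U;\Q)\to H^{10}_c(\A_3;K^-\otimes K^-)\to H^8_c(Z;\mathcal F\otimes\mathcal F).$$
The stacks $U$ and $\mathcal Q$ have the same coarse space, whose Poincar\'e polynomial is $1+x^6$ by \cite{L2}. The left-hand term is dual to $H^2(\mathcal Q;\Q)$ and therefore vanishes. The right-hand term is a cohomology group of top degree, so it can be computed on $\M_2\times\M_{1,1}$. It is the space of coinvariants of $\Sp_4(\Z)$ in $\HH\otimes\HH$, which has dimension one.
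\end{proof}

Next we introduce the Ceresa class. The group $H^1(\M_3;\W)\cong\Q(-2)$ is spanned by the class $\nu$ of the Ceresa cycle \cite{H1}. On the Torelli group, $\nu$ is a multiple of the Johnson homomorphism, which vanishes on Dehn twists along separating curves \cite{J}. These twists generate the kernel of $\pi_1(\M_3)\to\pi_1(\Mc)$. Hence $\nu$ extends uniquely to a non-zero class in $H^1(\Mc;\W)$, of Hodge type $(2,2)$.

The local system $\W$ has rank $14$ and carries a flat alternating form $(\ ,\ )$. Choose its sign so that $(-1)^p\,i\,(u,\bar u)>0$ for non-zero $u$ of type $(p,3-p)$. In a local flat basis $e_a$ of $\W$, write $\nu=\sum\nu^ae_a$ and put
$$\nu\cdot\nu=\sum_{a,b}\nu^a\wedge\nu^b\,(e_a,e_b)\in H^2(\Mc;\Q).$$
Define two operators by
\begin{align*}
\gamma&\colon H^k(\Mc;\V)\to H^{k+1}(\A_3;\V\otimes\W)(2),&\gamma(\alpha)&=t_*(\alpha\wedge\nu),\\
\varphi&\colon H^k(\A_3;\V\otimes\W)\to H^{k+1}(\Mc;\V)(-1),&\varphi\Big(\sum_b\beta^be_b\Big)&=\sum_{a,b}t^*\beta^b\wedge\nu^a\,(e_b,e_a).
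\end{align*}
They are morphisms of mixed Hodge structures and commute with $\eta$. The same formulas define them on $H^\bullet_c$, and hence on $G^\bullet$.

\begin{prop}\label{root}
There is a rational number $m>0$, independent of $\V$, such that
$$\gamma\varphi=-m\eta\qquad\text{and}\qquad\varphi\gamma=-m\eta,$$
both on cohomology and on cohomology with compact supports.
\end{prop}

\begin{proof}
By the projection formula, $\gamma\varphi$ is multiplication by a class in $H^2(\A_3;\End\W)$ whose trace is
$$t_*\sum_{a,b}\nu^a\wedge\nu^b\,(e_b,e_a)=-t_*(\nu\cdot\nu).$$
The boundary $B$ has codimension $3$. Propositions~\ref{hodge}\eqref{h2} and~\ref{vz}\eqref{v1} therefore show that $H^2(\A_3;\End\W)$ is spanned by $\eta\cdot\mathrm{id}$. Hence $\gamma\varphi=-m\eta$, where $m$ is defined by $t_*(\nu\cdot\nu)=14m\eta$.

To find the sign of $m$, note that $H^1(\Mc;\W)=\IH^1(\As;\W)$, again by Proposition~\ref{hodge}\eqref{h2}. Every class of degree $1$ is primitive. The class $\eta^5$ vanishes on $B$, so it lifts to a compactly supported class on $\A_3$. The Hodge--Riemann inequality \eqref{HR} for $\nu$ thus reads
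$$0<h(\nu)=\int_{\Mc}\eta^5\,(\nu\cdot\nu)=14m\int_{\A_3}\eta^6.$$
The last integral is positive because $\eta$ is ample, so $m>0$.

It remains to treat $\varphi\gamma$. Multiplication by $\nu$, together with the unit $\Q\to K$ and the trace $K\to\Q$, defines morphisms
$$f\colon\W\to K^-[1],\qquad g\colon K^-\to\W[1].$$
Only $K^-$ is involved because $\W$ is odd. After tensoring with $\V$, these morphisms induce $\varphi$ and $\gamma$. (Multiplying by $\nu$ on the left rather than on the right changes the sign of both composites, so this convention does not affect the argument.)

We have just shown that $gf=c\eta$ with $c\neq0$. Moreover $\eta^2\neq0$ in $H^4(\A_3;\Q)$, since a general complete intersection surface in $\As$ misses $B$. It follows that $g\eta f=c\eta^2\neq0$, so $\eta$ is a non-zero element of $\Hom(K^-,K^-[2])$. By Lemma~\ref{one} we have $fg=c'\eta$ for some $c'$. Finally,
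$$c^2\eta^2=(gf)(gf)=g(fg)f=cc'\eta^2,$$
whence $c'=c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lef}]
Let $k\leq5$ and $\alpha\in G^k(\Mc;\V)$. We use the embeddings \eqref{emb}. By hard Lefschetz there is a unique decomposition
$$\gamma\alpha=\beta_0+\eta\,\psi(\alpha),$$
with $\beta_0$ primitive and $\psi(\alpha)\in\IH^{k-1}(\As;\V\otimes\W)(1)$. The two maps of the theorem are $\varphi$ and $\psi$. By Proposition~\ref{root}, the composite $\psi\varphi$ is $-m$ times the embedding \eqref{emb}. Hence $\varphi$ is injective.

Suppose that $\psi$ is not injective. Its kernel is a Hodge substructure, so it contains a non-zero complex class $\alpha$ of pure type $(p,q)$. Then $\beta=\gamma\alpha$ has type $(p+2,q+2)$ and is primitive, that is, $\eta^{6-k}\beta=0$. Proposition~\ref{root} gives
$$-m\,\eta^{7-k}\alpha=\varphi(\eta^{6-k}\beta)=0,$$
so $\alpha$ is primitive too. By \eqref{HR},
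\begin{equation}\label{pos}
h(\alpha)>0\qquad\text{and}\qquad h(\beta)\geq0.
\end{equation}

We compute these numbers using a lift of $\alpha$ to $H^k_c$. On $\W$ we take the Hermitian form $i(u,\bar v)$, and on $\V\otimes\W$ the product form. Since $\beta$ has degree $k+1$ and $(\ ,\ )$ is alternating,
\begin{align*}
\langle\alpha\wedge\nu\wedge\overline{t^*\beta}\rangle
&=i\sum_{a,b}\langle\alpha\wedge\nu^a\wedge\overline{t^*\beta^b}\rangle\,(e_a,e_b)\\
&=i(-1)^k\langle\alpha\wedge\overline{\varphi\beta}\rangle
=-m\,i(-1)^k\,\eta\,\langle\alpha\wedge\bar\alpha\rangle.
\end{align*}
The constants in \eqref{HR} satisfy $\varepsilon_{k+1}=-i(-1)^k\varepsilon_k$. By the projection formula we obtain
\begin{align*}
h(\beta)&=(-1)^{p+2}\varepsilon_{k+1}\int_{\Mc}\eta^{5-k}\langle\alpha\wedge\nu\wedge\overline{t^*\beta}\rangle\\
&=-m\,(-1)^p\varepsilon_k\int_{\Mc}\eta^{6-k}\langle\alpha\wedge\bar\alpha\rangle=-m\,h(\alpha).
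\end{align*}
As $m>0$, this contradicts \eqref{pos}.
\end{proof}

Inner cohomology is pure, so $H^k_!$ is a quotient of $G^k$. Furthermore, $H^k_!$ and $H^{12-k}_!$ are dual up to a twist. The weights of the representation $\W$ are the eight vectors $(\pm1,\pm1,\pm1)$ and the six permutations of $(\pm1,0,0)$. Every highest weight in $\V_\lambda\otimes\W$ has the form $\lambda+\xi$, where $\xi$ is one of these vectors. Theorem~\ref{lef} and Proposition~\ref{vz}\eqref{v2} now give a vanishing theorem at every level, which does not depend on \cite{Ta}.

\begin{cor}
Let $\V=\V_\lambda\otimes\rho$ be as in Theorem~\ref{lef}. Suppose that $\lambda+\xi$ is not of the form $(a,0,0)$, $(a,a,0)$ or $(a,a,a)$ for any weight $\xi$ of $\W$. Then $H^k_!(\Mc;\V)=0$ for $k\neq6$.\qed
\end{cor}

\begin{proof}[Proof of Theorem~\ref{main}]
The classes $\nu$ and $\eta$ come from algebraic cycles defined over $\Q$. Hence $\gamma$, $\varphi$ and $\psi$ are Galois equivariant in $\ell$-adic cohomology. Proposition~\ref{root} and Theorem~\ref{lef} hold there by the comparison theorem. In the proofs of \eqref{m1} and \eqref{m2} we omit Tate twists and write $\IH^k=\IH^k(\As;\V_\lambda)$. By duality it suffices to consider $k\leq5$.

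\eqref{m1} By Theorem~\ref{lef} and Proposition~\ref{siegel}\eqref{s2}, the group $G^k(\Mc;\V_\lambda)$ is of Tate type. It vanishes unless $\lambda$ differs from some $(a,a,0)$ by a weight of $\W$. The partitions with this property belong to the three stated families. The same conclusions hold for the quotient $H^k_!$.

\eqref{m2} Let $\I$ be the intersection complex of $\V_\lambda$ on $\As$. For $k=5$ we use the exact sequence
$$0\to G^5(\Mc;\V_\lambda)\to\IH^5\to\Gr^W_{|\lambda|+5}H^5(B;\I).$$
We have seen that the first term is of Tate type. The last term is elliptic by Proposition~\ref{bound}, proved in the next section.

Now let $k\leq4$. The map $\eta\colon\IH^k\to\IH^{k+2}$ is injective. Consider its composite with the restriction
$$r\colon\IH^{k+2}\to H^{k+2}(\Mc;\V_\lambda).$$
By Proposition~\ref{root}, the map $r\eta$ factors through the lowest weight part of $H^{k+1}(\A_3;\V_\lambda\otimes\W)$. That part is a quotient of $\IH^{k+1}(\As;\V_\lambda\otimes\W)$, which is elliptic by Proposition~\ref{siegel}\eqref{s2}. So the image of $r\eta$ is elliptic.

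The kernel of $r$ is dual to the cokernel of $H^{10-k}_c(\Mc;\V_\lambda)\to\IH^{10-k}$. This cokernel embeds in $H^{10-k}(B;\I)$, which is elliptic by Proposition~\ref{bound}, because $10-k\geq6$. So the kernel of $r\eta$ is elliptic as well, and hence so is $\IH^k$.

\eqref{m3} Part \eqref{m2} and Proposition~\ref{bound} give
\begin{equation}\label{ect}
e_c(\Mc;\V_\lambda)\equiv T[\lambda]+s(R_\lambda),
\end{equation}
with $R_\lambda$ as in \eqref{R}. The complement of $\M_3$ in $\Mc$ consists of $\M_{2,1}\times\M_{1,1}$ and of curves with three elliptic components. The latter contribute only elliptic representations.

The Euler characteristic $e_c(\M_{1,1};\V_j)$ is zero for odd $j$. It equals $\Ll$ for $j=0$ and $-S[j+2]-1$ for even $j\geq2$. If $j$ is even, then $P_j$ has odd weight, so only the first cohomology of the fibres of $\M_{2,1}\to\M_2$ contributes. By Proposition~\ref{siegel}\eqref{s1},
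$$e_c(\M_{2,1};P_j)=-e_c(\M_2;P_j\otimes\HH)\equiv s(P_j\otimes\HH).$$
Therefore
$$e_c(\Mc\setminus\M_3;\V_\lambda)\equiv\Ll\,s(P_0\otimes\HH)-\sum_{j\geq2\text{ even}}(S[j+2]+1)\,s(P_j\otimes\HH).$$
Subtracting this from \eqref{ect} gives the formula.
\end{proof}

\section{Curves with a non-separating node}\label{bd}

In this section we compute the cohomology of the boundary $B$ modulo elliptic representations. As before, $|\lambda|$ is odd and $\I$ is the intersection complex of $\V_\lambda$. The local system $P_j$ on $\A_2$ is a sum of Tate twists of symplectic local systems, and it is pure of weight $|\lambda|-j$. Define the virtual local system
\begin{equation}\label{R}
R_\lambda=\sum_{j\text{ odd}}P_j\otimes(\Ll+\Sym^2\HH)-\sum_{j\text{ even}}P_j\otimes\HH-\Ll\sum_{j\geq2\text{ even}}P_j\otimes\HH.
\end{equation}

\begin{prop}\label{bound}
The groups $H^k(B;\I)$ with $k\geq6$ are elliptic, and so is $\Gr^W_{|\lambda|+5}H^5(B;\I)$. Moreover, $e_c(B;\I)\equiv-s(R_\lambda)$.
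\end{prop}

The Torelli map extends to $\Mb_3\to\As$, sending a stable curve to the Jacobian of its normalization. We split $B$ into the open part $\M_2$ and its closed complement $D$, and treat them separately.

\begin{lem}\label{D}
All the groups $H^k(D;\I)$ are elliptic.
\end{lem}

\begin{proof}
Put $n=|\lambda|$ and consider the proper map $\pi\colon\Mb_{3,n}\to\As$. Over a dense open subset, $\V_\lambda$ is a direct summand of $R^n\pi_*\Q_\ell$. By the decomposition theorem \cite{BBD}, a shift of $\I$ is a direct summand of a perverse cohomology sheaf of $R\pi_*\Q_\ell$. This is compatible with the Galois action, because the decomposition by supports is canonical.

Over $\overline\Q$ the complex $R\pi_*\Q_\ell$ is the sum of its shifted perverse cohomology sheaves. The associated spectral sequence therefore degenerates, also after restriction to $D$. Thus $H^k(D;\I)$ is a Galois subquotient of $H^\bullet(\pi^{-1}(D);\Q_\ell)$.

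The components of a curve in $\pi^{-1}(D)$ have geometric genus at most $1$. So $\pi^{-1}(D)$ is stratified by finite quotients of products of spaces $\M_{0,r}$ and $\M_{1,r}$. The cohomology of $\M_{0,r}$ is of Tate type. That of $\M_{1,r}$ is elliptic, by the Leray spectral sequence over $\M_{1,1}$ and the Eichler--Shimura isomorphism.
\end{proof}

\begin{lem}\label{stalk}
On $\M_2$, the sheaf $\mathcal H^b(\I)$ vanishes for $b>2$. For $b\leq2$ it is an iterated extension of Tate twists of symplectic local systems, whose weights are even and at most $|\lambda|+b$. The alternating sum of these sheaves is $R_\lambda$.
\end{lem}

\begin{proof}
Let $\mathcal C\to\M_2$ be the universal curve. The preimage of $\M_2\subset B$ in $\Mb_3$ is the smooth divisor
$$\Delta=[\mathcal C\times_{\M_2}\mathcal C/\mathfrak S_2].$$
A pair of distinct points gives the curve in which they are glued. A point of the diagonal gives a curve with a nodal rational tail.

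The monodromy around $\Delta$ is a transvection; let $N$ be its logarithm. The limit of the first cohomology of the curves has graded pieces $\sgn$, $\HH$ and $\Ll\otimes\sgn$. Here $\sgn$ is the sign character of $\mathfrak S_2$, which exchanges the branches of the non-separating node. On the associated graded of $\V_\lambda$, the operator $N$ acts through the second factor of $\Sp_4\times\SL_2$.

Let $v\colon\Mc\to\Mb_3$ be the inclusion. On $\Delta$, the complex $Rv_*\V_\lambda$ has two cohomology sheaves. The first is $\ker N$, with graded pieces $P_j\otimes\sgn^j$. The second is $(\operatorname{coker}N)(-1)$, with graded pieces $\Ll^{j+1}P_j\otimes\sgn^j$.

Let $u\colon\A_3\to\As$ be the inclusion, and let $\mathcal G$ be the restriction of $Ru_*u^*\I$ to $\M_2$. By Lemma~\ref{fib} and proper base change, $\mathcal G$ is the direct image of $(Rv_*\V_\lambda)|_\Delta$. On the stack $\M_2$, the cohomology sheaves of this direct image are thus iterated extensions of Tate twists of symplectic local systems. Their alternating sum is
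$$\sum_j(1-\Ll^{j+1})\,P_j\otimes\big(H^\bullet(C\times C)\otimes\sgn^j\big)^{\mathfrak S_2},$$
where $H^\bullet(C)=1-\HH+\Ll$.

Passing to the coarse space removes the constituents of odd weight. For odd $j$, what remains of the last factor is the anti-invariant part of the even cohomology of $C\times C$, namely $\Ll+\Sym^2\HH$. For even $j$, what remains is the invariant part of the odd cohomology, namely $-(1+\Ll)\HH$. Hence
\begin{equation}\label{link}
[\mathcal G]=\sum_{j\text{ odd}}(1-\Ll^{j+1})\,P_j\otimes(\Ll+\Sym^2\HH)-\sum_{j\text{ even}}(1-\Ll^{j+1})(1+\Ll)\,P_j\otimes\HH.
\end{equation}

The stratum $\M_2$ has codimension $3$. By Proposition~\ref{hodge}\eqref{h4}, the restriction of $\I$ to it is $\tau_{\leq2}\mathcal G$, and the stated weight bounds hold. The class of $\tau_{\leq2}\mathcal G$ is the part of \eqref{link} of weight at most $|\lambda|+2$. This part is \eqref{R}.
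\end{proof}

\begin{proof}[Proof of Proposition~\ref{bound}]
By Lemma~\ref{D} we may replace $H^\bullet(B;\I)$ with $H^\bullet_c(\M_2;\I)$. The latter is the abutment of a spectral sequence with terms $H^a_c(\M_2;\mathcal H^b(\I))$, where $0\leq b\leq2$. By Lemma~\ref{stalk} and Proposition~\ref{siegel}\eqref{s1}, the terms with $a\neq3$ are elliptic. This proves the statement for $k\geq6$, and gives
$$e_c(B;\I)\equiv e_c(\M_2;R_\lambda)\equiv-s(R_\lambda).$$

In total degree $5$, only $H^3_c(\M_2;\mathcal H^2(\I))$ remains to be considered. The weights of $\mathcal H^2(\I)$ are even and at most $|\lambda|+2$. Since $|\lambda|$ is odd, they are at most $|\lambda|+1$. So this group has weights at most $|\lambda|+4$ and does not contribute to $\Gr^W_{|\lambda|+5}$.
\end{proof}

\section{Intersection cohomology}\label{rev}

We state here, in the form used above, the results on intersection cohomology and on Siegel varieties on which the proofs rely. None of them is new.

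Let $X$ be an irreducible projective variety of dimension $d$ with an ample class $\eta$. Let $\V$ be a polarizable variation of Hodge structure of weight $w$ on a smooth dense open subset. We normalize its intersection complex $\I$ so that it restricts to $\V$ in degree $0$. A polarization gives a flat Hermitian form $\langle\ ,\ \rangle$ on the complexification, such that $(-1)^p\langle\ ,\ \rangle$ is positive definite on $\V^{p,w-p}$.

\begin{prop}[\cite{BBD,S1,S2}]\label{hodge}
Let $Y\subset X$ be closed of codimension $c\geq1$, and let $u\colon X^\circ\to X$ be the inclusion of its complement.
\begin{enumerate}
\item\label{h1} The group $\IH^k(X;\V)$ is pure of weight $k+w$. The groups $H^k(Y;\I)$ and $H^k_c(X^\circ;\I)$ have weights at most $k+w$, and $H^k(X^\circ;\I)$ has weights at least $k+w$. There are natural maps
$$\Gr^W_{k+w}H^k_c(X^\circ;\I)\hookrightarrow\IH^k(X;\V)\twoheadrightarrow W_{k+w}H^k(X^\circ;\I).$$
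\item\label{h2} The restriction $\IH^k(X;\V)\to H^k(X^\circ;\I)$ is an isomorphism for $k<c$.
\item For $k\leq d$ the map $\eta^{d-k}\colon\IH^k\to\IH^{2d-k}$ is an isomorphism. Call $x\in\IH^k$ primitive if $\eta^{d-k+1}x=0$, and put $\varepsilon_k=(-i)^{k^2}$. A non-zero primitive class of Hodge type $(p,k+w-p)$ satisfies
\begin{equation}\label{HR}
h(x):=(-1)^p\varepsilon_k\int_X\eta^{d-k}\langle x\wedge\bar x\rangle>0.
\end{equation}
The integral denotes the intersection pairing. If one of its two arguments has compact support in $X^\circ$, it is computed by the duality pairing on $X^\circ$.
\item\label{h4} Let $Y^\circ$ be an open subset of $Y$ that is the coarse space of a smooth Deligne--Mumford stack of dimension $d-c$. Suppose that the cohomology sheaves of $\mathcal G=(Ru_*u^*\I)|_{Y^\circ}$ come from local systems on this stack. Then $\I|_{Y^\circ}=\tau_{\leq c-1}\mathcal G$. The sheaf $\mathcal H^b(\mathcal G)$ has weights at most $w+b$ for $b<c$, and at least $w+b+1$ for $b\geq c$.
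\end{enumerate}
For local systems of geometric origin, everything except \eqref{HR} also holds $\ell$-adically.
\end{prop}

The sign in \eqref{HR} is the classical one. Indeed, a primitive form of type $(r,s)$ with $r+s=k$ requires the factor $i^{r-s}(-1)^{k(k-1)/2}=(-1)^r\varepsilon_k$. Coefficients in $\V^{p-r,w-p+r}$ contribute a further $(-1)^{p-r}$.

\begin{prop}\label{vz}
Let $\rho$ be a representation of $\Sp_6(\Z)$ with finite image, and assume that $-1$ acts trivially on $\mathbb U=\V_\kappa\otimes\rho$.
\begin{enumerate}
\item\label{v1} One has $\IH^2(\As;\mathbb U)=\eta\cdot H^0(\A_3;\mathbb U)$.
\item\label{v2} If $\IH^j(\As;\mathbb U)\neq0$ for some $j\leq4$, then $\kappa$ is of the form $(a,0,0)$, $(a,a,0)$ or $(a,a,a)$.
\end{enumerate}
\end{prop}

\begin{proof}
Intersection cohomology equals $L^2$-cohomology \cite{L1,SS}, which is a sum of $(\mathfrak g,K)$-cohomology groups of unitary representations \cite{BC}. By \cite{VZ}, a representation that contributes is attached to a Levi subgroup
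$$\prod_iU(p_i,q_i)\times\Sp_{2r}(\mathbf R),\qquad r+\sum_i(p_i+q_i)=3.$$
The weight $\kappa$ must be constant on each unitary block and zero in its last $r$ entries. The cohomology starts in degree $6-\sum p_iq_i-r(r+1)/2$.

This degree is at most $2$ only for $r=3$, which gives the trivial representation. This proves \eqref{v1}. It is at most $4$ only if $r\geq2$, or if the Levi subgroup is $U(1,1)\times\Sp_2(\mathbf R)$, $U(2,1)$ or $U(1,2)$. This proves \eqref{v2}.
\end{proof}

At level one the Galois representations themselves are known.

\begin{prop}\label{siegel}
Let $a+b$ and $|\kappa|$ be even.
\begin{enumerate}
\item\label{s1} \emph{(Petersen \cite{P}.)} The group $H^k_c(\A_2;\V_{a,b})$ is elliptic for $k\neq3$, and $H^3_c(\A_2;\V_{a,b})\equiv S[a-b,b+3]$. The same holds for $\M_2$, since its complement in $\A_2$ is $\Sym^2\A_1$.
\item\label{s2} \emph{(Ta\"ibi \cite{Ta}.)} The group $\IH^j(\As;\V_\kappa)$ is elliptic for $j\neq6$. For $j\leq4$ it is of Tate type, and it vanishes unless $\kappa_1=\kappa_2$ and $\kappa_3=0$.
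\end{enumerate}
\end{prop}

Statement \eqref{s2} is the genus $3$ case of the description in \cite{Ta} of intersection cohomology as a sum over Arthur parameters. Tempered parameters contribute only to degree $6$. Writing $f,f'$ for elliptic eigenforms of level one, the remaining parameters are
$$[7],\qquad f[2]\oplus[3],\qquad f[2]\oplus\Sym^2f',\qquad(f\otimes f')\oplus[3].$$
Their contributions are built from Tate twists and the representations attached to $f$ and $f'$. Only the first two parameters reach degrees $j\leq4$. They require $\kappa_1=\kappa_2$ and $\kappa_3=0$, and in those degrees they contribute Tate classes.

\begin{thebibliography}{dCM}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BF]{BF} J.~Bergstr\"om and C.~Faber, \emph{Cohomology of moduli spaces via a result of Chenevier and Lannes}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

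\bibitem[BFG]{BFG} J.~Bergstr\"om, C.~Faber and G.~van der Geer, \emph{Siegel modular forms of degree three and the cohomology of local systems}, Selecta Math. 20 (2014).

\bibitem[BW]{BW} J.~Bergstr\"om and T.~Wennink, \emph{Deligne's weight spectral sequence and tautological cohomology of the moduli space of curves}, arXiv:2603.26962.

\bibitem[BC]{BC} A.~Borel and W.~Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).

\bibitem[dCM]{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[CFG]{CFG} F.~Cl\'ery, C.~Faber and G.~van der Geer, \emph{Concomitants of ternary quartics and vector-valued Siegel and Teichm\"uller modular forms of genus three}, Selecta Math. 26 (2020).

\bibitem[EW]{EW} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. 180 (2014).

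\bibitem[F]{F} G.~Faltings, \emph{On the cohomology of locally symmetric Hermitian spaces}, Lecture Notes in Math. 1029, Springer, 1983.

\bibitem[vdG]{vdG} G.~van der Geer, \emph{Curves over finite fields and moduli spaces}, arXiv:2112.08704.

\bibitem[G]{G} E.~Getzler, \emph{Resolving mixed Hodge modules on configuration spaces}, Duke Math. J. 96 (1999).

\bibitem[GK]{GK} E.~Getzler and M.~Kapranov, \emph{Modular operads}, Compositio Math. 110 (1998).

\bibitem[H1]{H1} R.~Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in Current topics in complex algebraic geometry, MSRI Publ. 28, 1995.

\bibitem[H2]{H2} R.~Hain, \emph{The rational cohomology ring of the moduli space of abelian 3-folds}, Math. Res. Lett. 9 (2002).

\bibitem[HR]{HR} R.~Hain and D.~Reed, \emph{Geometric proofs of some results of Morita}, J. Algebraic Geom. 10 (2001).

\bibitem[J]{J} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. 249 (1980).

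\bibitem[L1]{L1} E.~Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).

\bibitem[L2]{L2} E.~Looijenga, \emph{Cohomology of $\M_3$ and $\M_3^1$}, in Mapping class groups and moduli spaces of Riemann surfaces, Contemp. Math. 150, 1993.

\bibitem[P]{P} D.~Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem[S1]{S1} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[S2]{S2} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[SS]{SS} L.~Saper and M.~Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990).

\bibitem[Ta]{Ta} O.~Ta\"ibi, \emph{The Euler characteristic of $\ell$-adic local systems on $\A_n$}, preprint, 2025.

\bibitem[To]{To} O.~Tommasi, \emph{Rational cohomology of $\M_{3,2}$}, Compositio Math. 143 (2007).

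\bibitem[VZ]{VZ} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. 53 (1984).

\end{thebibliography}

\end{document}
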